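# Necklaces and Convolutions Revisited: Optimal Decision Trees and Faster Algorithms for Real Inputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two necklaces with $n$ beads each at arbitrary real positions, we find their best $\ell_1$ or $\ell_\infty$ alignment in $O(n^{1.969})$ expected time on a real RAM, with high probability. The same bound holds for $(\min,+)$ and $(\mathrm{median},+)$ convolution of real vectors. In the nonuniform linear decision tree model, we show that $\ell_1$ alignment and $(\mathrm{median},+)$ convolution have complexity $\Theta(n\lg n)$. The upper bound comes from a new tree for point location, which also sorts $X+Y$ and solves 3SUM with an optimal $O(n\lg n)$ queries. The best previous bound was $O(n\lg^2 n)$. The other two problems are strictly easier for randomized trees: $O(n\lg^{2/3}n)$ expected queries suffice for $\ell_\infty$ alignment and $(\min,+)$ convolution.

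## 1 Introduction

Is it harder to align two necklaces than to sort their beads? Toussaint [24] posed the alignment problem as a way to compare musical rhythms, and asked whether it can be solved in subquadratic time. Bremner et al. [5] showed that it can, by a polylogarithmic factor on the real RAM and by a polynomial factor in linear decision trees. We improve the best known bounds in both models. For the $\ell_1$ norm in decision trees we settle the question: alignment costs the same as sorting, up to a constant factor.

**Necklace alignment problem.** The input is two sorted vectors $\vec x,\vec y\in[0,1)^n$, viewed as points on a circle of circumference 1. We seek an *offset* $c$ and a *shift* $s$ minimizing the $\ell_p$ norm of the $n$ circular distances between $x_i+c$ and $y_{(i+s)\bmod n}$. For fixed even $p$, the Fast Fourier Transform (FFT) solves this problem in $O(n\lg n)$ time [5]. Our concern is with $p=1$ and $p=\infty$.

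**Convolution.** The $k$th entry of the $(\min,+)$ convolution of two vectors is $\min_i(x_i+y_{k-i})$, and $(\mathrm{median},+)$ convolution takes the median instead. Bremner et al. solve $(\min,+)$ convolution and $\ell_\infty$ alignment in $O(n^2(\lg\lg n)^3/\lg^2n)$ time. They solve $(\mathrm{median},+)$ convolution and $\ell_1$ alignment in $O(n^2(\lg\lg n)^2/\lg n)$ time. Williams [25] improved the first convolution to $n^2/2^{\Omega(\sqrt{\lg n})}$, and Chan [7] improved the second to $n^2(\lg\lg n)^{O(1)}/\lg^2n$.

Recently, Alman and Vassilevska Williams [1] reported truly subquadratic 3SUM and truly subcubic all-pairs shortest paths. Their results extend to real inputs through reductions of Chan, Vassilevska Williams, and Xu [9]. This makes real $(\min,+)$ convolution truly subquadratic, with an exponent above $1.99$. The same route may well handle medians, although we have not seen this stated.

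For *integer* 3SUM, Chan, Itakura, Ma, and Yu [8] obtain $O(n^{1.965})$ time and Carmel [6] obtains $O(n^{1.921})$. Both algorithms depend on hashing. Fischer, Polak, and Schmidt [12, 13] give real-to-integer reductions for 3SUM and shortest paths. For 3SUM, their reduction turns a saving of $\epsilon$ in the exponent into a saving of $\Omega(\epsilon^4)$.

**Connections to $X+Y$.** The two convolutions select one order statistic from each antidiagonal of the matrix $X+Y=(x_i+y_j)$. Using ideas from Fredman's work on sorting this matrix [15], Bremner et al. built linear decision trees of depth $O(n\sqrt n)$ for minima and $O(n\sqrt{n\lg n})$ for medians. Kane, Lovett, and Moran [19] later sorted all of $X+Y$, and solved 3SUM, with $O(n\lg^2n)$ linear queries. As far as we know, this is the best previous bound for all four of our problems. Nearly optimal trees for general point location are given in [17]. Bardales Roncalla, Laber, and Cicalese [3] reported computational evidence for an $\Omega(n\lg n)$ lower bound on $(\min,+)$ convolution.

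**Our results.** A linear decision tree branches on the sign of an affine function of the input, and only these queries are counted. In this model we give:

1. deterministic trees of depth $O(n\lg n)$ for all four problems, for sorting $X+Y$, and for 3SUM (Section 3.1);
2. matching lower bounds for $\ell_1$ alignment and $(\mathrm{median},+)$ convolution, which also hold for zero-error randomized trees (Section 3.2);
3. zero-error randomized trees of expected depth $O(n\lg^{2/3}n)$ for $\ell_\infty$ alignment and $(\min,+)$ convolution (Section 4).

On the real RAM, without the floor function, we give:

4. algorithms for all four problems that run in $O(n^{1.969})$ expected time and are correct with high probability (Section 5).

We do not claim that the bounds in items 3 and 4 are optimal. Section 6 describes the remaining gaps.

## 2 From the Circle to the Line

As in [5], we first unroll the circle. Set $x_{i+n}=x_i+1$ and $y_{j+n}=y_j+1$. For $0\le s<n$, let $d^s_i=y_{i+s}-x_i$, where $0\le i<n$.

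**Lemma 1.** *Any pair $(s,c)$ minimizing the $\ell_p$ norm of $(d^s_i-c)_{i}$ gives an optimal alignment, with offset $c \bmod 1$.*

*Proof.* Circular distances are at most linear distances, so it suffices to turn a circular alignment into a linear one of no greater cost. Match each bead to the nearest copy of its partner on the line. This gives a bijection $\sigma$ of $\mathbb Z$ with $\sigma(i+n)=\sigma(i)+n$.

If $\sigma(i)>\sigma(i+1)$, exchange these two partners in every period. By convexity the cost does not increase, and the number of crossings per period drops. We end with $\sigma(i)=i+s$. Changing $c$ by an integer brings $s$ into $[0,n)$. ∎

The vectors $d^s$ are antidiagonals of $X+Y$ for $X=\langle -x_{n-1},\dots,-x_0\rangle$ and $Y=\langle y_0,\dots,y_{2n-1}\rangle$. For $p=1$, the best offset for shift $s$ is a median of $d^s$. For $p=\infty$, it is the midpoint of the minimum and the maximum.

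## 3 $\ell_1$ Alignment and $(\mathrm{median},+)$ Convolution in Decision Trees

### 3.1 Upper Bound via Point Location

Let $H$ be a set of $m$ linear forms on $\mathbb R^d$ whose coefficients are integers of absolute value at most $2^L$, where $L\ge1$. We want the sign of every $h\in H$ at an unknown point $x$.

Following Kane, Lovett, and Moran [19], we work in rounds. Each round examines a small sample of the unresolved forms and infers the signs of many others. We use their generalized comparisons $h\pm th'$ [18]. Two changes give the optimal depth. First, a maximum-volume basis (a barycentric spanner [2]) shows that samples of size $O(d)$ suffice. Second, we apply Fredman's biased search [15] with a single potential for *all* rounds.

Put $\kappa=d!\,2^{dL}$ and $R=4d\kappa$. We say that $x'$ *resembles* $x$ on $S\subseteq H$ if two conditions hold:

- Every form in $S$ has the same sign at $x$ and $x'$.
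- Whenever $h,h'\in S$ and $0<|h(x)|\le|h'(x)|$, the values of $|h/h'|$ at $x$ and $x'$ are either within a factor $1+\frac1{4d}$ of each other or both at most $1/R$.

The set $S$ *settles* a form $h$ at $x$ if $h$ has the same sign at all points that resemble $x$ on $S$. Enlarging $S$ preserves this property.

**Lemma 2.** *For every $x$ and $S\subseteq H$, some $B\subseteq S$ with $|B|\le d$ settles every form of $S$ at $x$.*

*Proof.* From the forms of $S$ that vanish at $x$, choose a basis $B_0$ of their span. It settles all of those forms. Extend $B_0$ to a basis $B\subseteq S$ of the span of $S$, maximizing
$$|\det B|\Big/\prod_{b\in B\setminus B_0}|b(x)|.$$

Let $h=\sum_{b\in B}c_bb$ be a form of $S$ with $h(x)\neq0$. Exchanging $b\in B\setminus B_0$ for $h$ multiplies the displayed quantity by $|c_bb(x)/h(x)|$. Hence $|c_bb(x)|\le|h(x)|$ for all $b\in B$. By Cramer's rule, any two nonzero coefficients $c_b$ are within a factor $\kappa$ in absolute value.

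Let $b^*$ maximize $|b(x)|$ subject to $c_b\ne0$. Suppose that $x'$ resembles $x$ on $B$, and scale $x'$ by a positive number so that $b^*(x')=b^*(x)$. We claim that for every $b\in B$,
$$|c_bb(x')-c_bb(x)|\le |h(x)|/(4d).$$
If $c_bb(x)=0$, both terms vanish. If the ratios $|b/b^*|$ at the two points are within a factor $1+\frac1{4d}$, the claim follows from $|c_bb(x)|\le|h(x)|$. Otherwise both terms have the same sign and absolute value at most $\kappa|c_{b^*}b^*(x)|/R\le|h(x)|/(4d)$.

Summing over $b$ gives $|h(x')-h(x)|\le|h(x)|/4$. ∎

The next step is the standard sample compression argument [22].

**Lemma 3.** *Fix $x$ and a nonempty $U\subseteq H$. With probability at least $1-2^{-d}$, a set of $8d$ independent uniform samples from $U$ settles at least half of $U$ at $x$.*

*Proof.* Suppose that it does not. By Lemma 2, the samples in some set of at most $d$ positions settle less than half of $U$, yet settle all the other samples. For fixed positions this has probability at most $2^{-7d}$. There are at most $(8e)^d<2^{5d}$ sets of positions. ∎

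**Theorem 4.** *A linear decision tree of depth $O(d\lg(2mdL))$ determines the signs of all forms in $H$.*

*Proof.* Let $t_j=(1+\frac1{4d})^{j/(8d)}$ for $0\le j\le J$, where $J=O(d^2\lg R)$ is large enough that $t_J\ge R$. Every query will belong to the fixed family
$$H^*=H\cup\{h\pm t_jh' : h,h'\in H,\ 0\le j\le J\}.$$
The sign vectors of $H^*$ divide $\mathbb R^d$ into $N\le(2|H^*|+1)^d$ cells, so $\lg N=O(d\lg(2mdL))$. Fix a representative point in each cell.

Let $\mathcal C$ be the set of cells consistent with the answers so far. Let $U$ be the set of forms in $H$ whose sign is not the same on all of these cells. We stop when $U$ is empty. Otherwise, by Lemma 3 and averaging, some $S\subseteq U$ with $|S|\le 8d$ settles half of $U$ at all but $2^{-d}|\mathcal C|$ of the representatives of $\mathcal C$. A round consists of three steps:

1. Query the sign of each form in $S$.
2. Sort the nonzero numbers $|h(x)|$, for $h\in S$, by insertion.
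3. Locate the ratio of each two consecutive numbers among $t_0,\dots,t_J$.

Any two points giving the same answers resemble each other on $S$. Indeed, the ratio of two sorted numbers is a product of fewer than $8d$ consecutive ratios, each at least 1. Each factor is known either to within a factor $t_1$ or to be at least $R$.

*Number of rounds.* Suppose that $S$ settles half of $U$ at the representative of some cell surviving the round. Then $|U|$ is halved. If there is no such cell, $|\mathcal C|$ shrinks by a factor $2^d$. So there are at most $1+\lg m+(\lg N)/d$ rounds.

*Number of queries.* Steps 2 and 3 consist of $O(d)$ searches in sorted lists, and the outcome of each search is determined by the cell. Weight each possible outcome by its number of cells in $\mathcal C$. Compare with the one or two list entries that delimit the weighted median outcome. This either finishes the search or halves $|\mathcal C|$, and in the latter case we repeat.

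Each round therefore uses $O(d)$ queries, plus two for each halving. Since $\mathcal C$ never grows, there are at most $\lg N$ halvings over all rounds together. The depth is $O(d(1+\lg m)+\lg N)$. ∎

**Corollary 5.** *Linear decision trees of depth $O(n\lg n)$ sort $X+Y$, solve 3SUM, compute $(\min,+)$ and $(\mathrm{median},+)$ convolutions, and solve $\ell_1$ and $\ell_\infty$ necklace alignment.*

*Proof.* To sort $X+Y$, apply Theorem 4 to the forms $x_i+y_j-x_{i'}-y_{j'}$. For 3SUM, use the sums of three variables. The sorted order of $X+Y$ determines both convolutions. It also determines the order of each vector $d^s$, which makes the cost of shift $s$ a known affine function of the input. Another $n-1$ queries find the best shift. ∎

Theorem 4 likewise gives depth $O(kn\lg n)$ for $k$-SUM. For Subset Sum it gives $O(n^2)$, matching the lower bound of Dobkin and Lipton [11].

### 3.2 Lower Bounds

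We require each leaf to name an entry attaining each median, or an optimal shift, as appropriate.

**Theorem 6.** *Both $(\mathrm{median},+)$ convolution and $\ell_1$ necklace alignment require $\Omega(n\lg n)$ linear queries, even in expectation for zero-error randomized trees.*

*Proof.* Let $r=\lfloor n/10\rfloor\ge2$. For each problem we give $r!$ inputs that must reach distinct leaves of any correct tree. Their average depth is then at least $\log_3 r!$, which also proves the randomized claim.

For convolution, let $\vec y=0$. Let $\vec x$ consist of $r$ zeros, then $r$ distinct numbers from $(0,1)$ in any order, then twos. For $1\le i\le r$, the median of the first $2r+2i-1$ entries is the $i$th smallest of the $r$ numbers. Thus the output determines their order.

For alignment, let $x_i=(i+\epsilon\xi_i)/n$ and $y_j=(j+\epsilon\eta_j)/n$, where $\epsilon$ is tiny and $\xi,\eta$ are nonnegative. Read indices of $\xi$ and $\eta$ modulo $n$. If fewer than $n/2$ entries of $\xi$ and $\eta$ together are nonzero, the median of $(\xi_i-\eta_{i+s})_i$ is zero. The cost of shift $s$ is then $\epsilon/n$ times
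$$\sum_i|\xi_i-\eta_{i+s}|=\sum_i\xi_i+\sum_j\eta_j-2\,\Phi(s),\qquad\text{where }\Phi(s)=\sum_i\min(\xi_i,\eta_{i+s}).$$
So the optimal shifts are those maximizing $\Phi$.

Let $K=10r^2$, and let $\pi$ be a permutation of $\{1,\dots,r\}$. Set $\xi_i=2i$ and $\eta_i=2\pi(i)+1$ for $1\le i\le r$. For $|s|<r$, let $F_s$ be the sum of $\min(\xi_i,\eta_{i+s})$ over $1\le i,i+s\le r$. The only other nonzero entries are
$$\xi_{4r}=2K,\qquad \eta_{4r+s}=K-F_s\quad(|s|<r),\qquad \eta_{5r}=K+\tfrac14 .$$
Then $\Phi(s)=K$ for $|s|<r$, and $\Phi(r)=K+\frac14$. Every other shift has $\Phi(s)\le r(r+1)+2r+1<K$. Hence $r$ is the unique optimal shift.

Now take $\pi\ne\pi'$. Choose $j$ with $\pi(j)<\pi'(j)$, and put $i=\pi'(j)$ and $s=j-i$. Then $\eta_j+1\le\xi_i\le\eta'_j-1$. At the midpoint of the two inputs, the term $\min(\xi_i,\eta_j)$ exceeds the average of its two values by at least $\frac12$. Every other term of $\Phi(s)$ is concave. So at the midpoint $\Phi(s)\ge K+\frac12$, while $\Phi(r)=K+\frac14$, and shift $r$ is not optimal. The inputs reaching a leaf form a convex set, so $\pi$ and $\pi'$ reach different leaves. ∎

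## 4 $\ell_\infty$ Alignment and $(\min,+)$ Convolution in Decision Trees

For minima, we can restrict point location to a small random subset of the variables. The other variables are then bounded from below in terms of this subset.

**Theorem 7.** *The $(\min,+)$ convolution of two vectors of length $O(n)$ can be computed with no error using $O(n\lg^{2/3}n)$ expected linear queries.*

*Proof.* Let $\beta=\lg^{-1/3}n$. Form three index sets $I,J,J'$, including each index in each set independently with probability $\beta$. Consider the variables $x_i$ for $i\in I$ and $y_j$ for $j\in J\cup J'$. Apply Theorem 4 to all integer forms of $\ell_1$ norm at most 10 in these variables. This takes $O(\beta n\lg n)$ expected queries. Afterwards, any two signed sums of at most five sampled variables can be compared for free. Now proceed as follows.

1. For each $k$, let $z_k$ be the least $x_i+y_j$ with $i\in I$, $j\in J$, and $i+j=k$. Let $z_k=+\infty$ if there is no such pair.
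2. For each $i$, scan the numbers $z_{i+j}-y_j$, for $j\in J'$, in decreasing order until one is at most $x_i$. Call it $\hat x_i$. Let $\hat x_i=-\infty$ if there is none.
3. For each $j$, scan the numbers $z_{i+j}-\hat x_i$, over all $i$, in decreasing order until one is at most $y_j$. This identifies the *candidates*, the pairs $(i,j)$ with $\hat x_i+y_j<z_{i+j}$.
4. For each $k$, take the minimum of $z_k$ and the sums of the candidates on antidiagonal $k$.

The result is correct because $\hat x_i\le x_i$. Step 1 and the orders used in the scans are free. Every number passed in a scan belongs to a candidate. So steps 2–4 use $O(n)$ queries plus $O(1)$ per candidate.

There are two kinds of candidates. The pairs on one antidiagonal are sampled independently with probability $\beta^2$, so in expectation at most $1/\beta^2$ of them have $x_i+y_j<z_{i+j}$. Every other candidate has $\hat x_i<z_{i+j}-y_j\le x_i$. Since $J'$ is independent of $z$, there are at most $1/\beta$ of these for each $i$, in expectation. The total is $O(\beta n\lg n+n/\beta^2)=O(n\lg^{2/3}n)$. ∎

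Applying Theorem 7 to the minima and maxima of the vectors $d^s$, and then comparing the $n$ shifts, gives the following.

**Corollary 8.** *The $\ell_\infty$ necklace alignment problem can be solved with no error using $O(n\lg^{2/3}n)$ expected linear queries.*

## 5 Alignment and Convolution on the Real RAM

Throughout this section, running times are expected and outputs are correct with high probability. The notation $\tilde O$ hides powers of $\lg n$.

We reduce our problems to one counting problem. We solve that problem first for integers, then for reals generated by a few numbers, and finally for arbitrary reals.

### 5.1 Reducing to the Threshold Problem

Let $n$ be a large prime. An *instance* has three *sides* $V_1,V_2,V_3$, each a subset of its own copy of $\mathbb Z_n$. Every vertex $v$ has a real *value* $x_v$ and a real *weight*. A *triple* is an element $e=(u,v,w)$ of $V_1\times V_2\times V_3$ with $u+v+w=0$. Its *sum* is $x(e)=x_u+x_v+x_w$, and its weight is the product of its three weights. Any two vertices lie in at most one triple.

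To *tally* a set of triples is to compute, for every vertex, the total weight of the members containing it. The set of all triples can be tallied by FFT in $\tilde O(n)$ time. The *threshold problem* is to tally the triples with negative sum. The other inequalities follow by negating values or taking complements.

The *list* of $w\in V_3$ consists of the numbers $x_u+x_v$ over the triples $(u,v,w)$. Suppose that each $w$ has a real *target*, which need not be known explicitly. A *probe* takes one element from each list and compares it with that list's target.

**Lemma 9.** *With $\tilde O(1)$ probes and threshold problems, we can find in every list the elements nearest to the target from below and from above. The threshold problems change only the weights and the values on $V_3$, and each new value $x_w$ is the negative of an element of the list of $w$.*

*Proof.* We run randomized binary search in all lists at once. Each list has a current open interval whose endpoints are list elements or infinite. We need a uniformly random list entry from each interval.

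Keep each $u\in V_1$ with probability $2^{-j}$. Give the kept vertices weight 1, and in a second run give them weight $u$. Give the discarded vertices weight 0, and the other sides weight 1. Differences of tallies yield, for each $w$, the number of kept entries in its interval and the sum of their indices $u$. When the number is 1, we have identified an entry, and by symmetry it is uniform.

For a nonempty interval this happens with constant probability for some $0\le j\le\lceil\lg n\rceil$. So $O(\lg^2n)$ attempts suffice for all lists. A probe then shrinks each interval, or hits the target. With high probability all searches end within $O(\lg n)$ rounds. ∎

**Theorem 10.** *Both convolutions, and $\ell_1$ and $\ell_\infty$ necklace alignment, reduce to $\tilde O(1)$ threshold problems of size $O(n)$.*

*Proof.* Place the two vectors on $V_1$ and $V_2$, modulo a prime large enough to prevent wraparound. The list of $-k\in V_3$ is then the $k$th antidiagonal. Take any desired order statistic as its target. A probe amounts to computing ranks, which takes two threshold problems with unit weights. This gives both convolutions and, by Lemma 1, $\ell_\infty$ alignment.

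For $\ell_1$ alignment, let $c_s$ be a median of $d^s$. The cost of shift $s$ is
$$\sum_i(d_i^s-c_s)-2\sum_{i:\,d_i^s<c_s}(y_{i+s}-x_i-c_s).$$
It is obtained from tallies with weights $1$, $x_i$, and $y_j$. ∎

### 5.2 Integer Values via Subset Convolution

We use the following result of Björklund et al. [4], in the form given in [8] and [6, Theorem 3.1].

**Theorem 11** [4, 8]. *Let $f$ and $g$ be integer functions on the $t$-subsets of an $M$-element set, and let $1\le r\le t$. After $\binom M{\le 2t-r}M^{O(1)}$ preprocessing operations, we can evaluate $\sum_{A\subset S,\,|A|=t}f(A)g(S\setminus A)$ at any $2t$-set $S$ in $\binom{2t}{\le r}M^{O(1)}$ operations.*

The next lemma adapts Carmel's representation of numbers by random sets [6] to the task of listing. We write $\mathrm h$ for the binary entropy function.

**Lemma 12.** *Let $q$ be an odd prime. Give each vertex a color in $\mathbb Z_q$ and an $O(\lg n)$-bit integer label. Call a triple* marked *if its colors sum to zero and its labels do not. Let $\Delta\ge1$, $D=nq/\Delta$, and $Z=nq\Delta$. Suppose that $D\ge n^{0.01}$ and $D^{4.2}\le Z\le n^{2.1}$. Then for any fixed $0<\delta\le\frac1{16}$, in time*
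$$\tilde O\!\left(Z\,(D^{1.6}/Z)^{\delta}+|V_3|\,\Delta\, D^{\mathrm h(\delta)}+n^{1.4}\right)$$
*we can output a set of marked triples that includes all those through each $w\in V_3$ lying in at most $\Delta$ marked triples.*

*Proof.* Let $\Gamma=\mathbb Z_n\times\mathbb Z_q$, so $|\Gamma|^2=ZD$. Write $\bar v\in\Gamma$ for a vertex together with its color. Choose $t$ maximal with $4^t\le D/4$, and then $M$ maximal with $\binom M{2t}\le Z/100$. Since $\binom{14t}{2t}\le(4^t)^{4.15}\le Z/100$, we have $\alpha:=2t/M\le\frac17$. Also $M=O(\lg n)$ and $\binom M{2t}=\Theta(Z)$. The number $\Lambda=\binom M{2t}\binom{2t}t$ of ordered pairs of disjoint $t$-sets satisfies $\tilde\Omega(|\Gamma|^2)\le\Lambda\le|\Gamma|^2/400$.

*One trial.* Choose $\gamma_1,\dots,\gamma_M,\beta_1,\beta_2\in\Gamma$ uniformly and independently, and put $\phi(A)=\sum_{i\in A}\gamma_i$. We say that

- a $t$-set $A$ *represents* $u\in V_1$ if $\bar u=\beta_1+\phi(A)$;
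- a $t$-set $B$ *represents* $v\in V_2$ if $\bar v=\beta_2+\phi(B)$;
- a $2t$-set $S$ *represents* $w\in V_3$ if $\bar w=-\beta_1-\beta_2-\phi(S)$.

Suppose that $S$ represents $w$, and that the parts of a split $S=A\sqcup B$ represent $u$ and $v$. Then $(u,v,w)$ is a triple whose colors sum to zero, and we say that the split *exposes* it. Let $\ell(e)$ be the label sum of a triple.

For every $S$ representing a vertex of $V_3$, compute $\sum\ell(e)$ and $\sum u\,\ell(e)$, summing over the splits of $S$ that expose a triple $e=(u,v,w)$. This takes $O(1)$ evaluations in Theorem 11, which we use with $r=\lceil2\delta t\rceil$. If exactly one split exposes a marked triple, the quotient of the two sums is its vertex $u$. We check each proposed triple before outputting it.

*Success probability.* Fix a marked triple $(u,v,w)$ such that $w$ lies in at most $\Delta$ marked triples. For disjoint $t$-sets $A,B$, let $\mathcal E_{A,B}$ be the event that they represent $u$ and $v$. It has probability $|\Gamma|^{-2}$ and is independent of the $\gamma_i$. Condition on this event.

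For any other split $(A',B')$ of $A\cup B$, the point $\beta_1+\phi(A')$ is uniform. So the probability that some other split exposes a marked triple is at most $4^t\Delta/|\Gamma|\le\frac14$.

Next consider a pair $(A',B')$ with a different union. The event $\mathcal E_{A',B'}$ requires $\phi(A')=\phi(A)$ and $\phi(B')=\phi(B)$. At most $2\binom{M-t}t\le2\sqrt\Lambda\le|\Gamma|/10$ pairs have $A'=A$ or $B'=B$, and each has probability $1/|\Gamma|$. For the remaining pairs, $1_{A'}-1_A$ and $1_{B'}-1_B$ are nonzero $\{0,\pm1\}$ vectors. They are not equal, by disjointness, and not opposite, because the unions differ. Hence they are linearly independent modulo $n$ and modulo $q$, and each such pair has probability $|\Gamma|^{-2}$.

With conditional probability at least $1-\frac14-\frac1{10}-\frac1{400}>\frac12$, therefore, the triple is found and no other event $\mathcal E_{A',B'}$ occurs. These outcomes are disjoint for different $(A,B)$. So a trial succeeds with probability at least $\Lambda/(2|\Gamma|^2)$, and $\tilde O(1)$ trials suffice.

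*Running time.* For $\alpha\le\frac17$ we have $(1-\alpha)^{-M}\le(4^t)^{1.6}$, so
$$\binom M{2t}\le2^{M\mathrm h(\alpha)}\le\Big(\frac{1-\alpha}\alpha\Big)^{2t}D^{1.6}.$$
It follows that
$$\binom M{\le2t-r}=O\!\left(\binom M{2t}\Big(\frac\alpha{1-\alpha}\Big)^{r}\right)=O\big(Z(D^{1.6}/Z)^\delta\big),$$
which bounds the preprocessing. The expected number of sets $S$ to evaluate is $|V_3|\binom M{2t}/|\Gamma|\le|V_3|\Delta$, and each costs $\tilde O(D^{\mathrm h(\delta)})$.

To enumerate these sets, index all $(2t-r)$-sets by their value of $\phi$ and their largest element. For each $w$ and each choice of the $r$ largest elements of $S$, look up the possible remainders. There are $\binom Mr=O((e/(\alpha\delta))^{2\delta t})=O(D^{0.35}Z^{1/16})=O(n^{0.4})$ choices for each $w$. ∎

From now on, $G=\lceil n^{0.044}\rceil$. An instance is *$m$-thin* if two of its sides have at most $m$ vertices, and we always assume $n^{0.968}\le m\le n$. Part (a) below uses the familiar method of counting modulo a prime and subtracting the false positives, as in [10]. It uses a sum-of-squares certificate, as in [8].

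**Lemma 13.** *Suppose that an $m$-thin instance has integer values of at most $\sqrt n$ bits. Let $E$ be its set of triples with sum zero. Then we can*

*(a) tally $E$ in time $\tilde O(nm\cdot n^{-0.076})$;*

*(b) list $E$ in time $\tilde O((|E|+nm/G)\,n^{0.0125})$.*

*Proof.* Reduce the values modulo a random prime $P$ of sufficiently large polynomial size. With high probability, $E$ consists of the triples whose residues sum to $0$, $P$, or $2P$. Treating these three cases separately, we may assume that the values have $O(\lg n)$ bits. Rename the sides so that $|V_1|,|V_3|\le m$.

Given a parameter $Q=n^{\Omega(1)}$, choose a random prime $q\in[Q,2Q]$, and color each vertex by its value modulo $q$. A *false positive* is a triple outside $E$ whose colors sum to zero. Each $w\in V_3$ lies in at most $m$ triples, hence in $O((m/Q)\lg n)$ false positives in expectation. Put $\Delta=(m/Q)\lg^2n$. With probability at least $\frac12$, a given $w$ lies in at most $\Delta/2$ false positives. The parameters of Lemma 12 are $Z=\Theta(nm\lg^2n)$ and $D=\Theta(nQ^2/(m\lg^2n))$.

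(a) Use the values as labels, so that the marked triples are the false positives. Take $Q=\sqrt{m/n}\,(nm)^{1/8.4}$ and $\delta=\frac1{16}$. Then $D=\tilde\Theta((nm)^{1/4.2})$ and $D^{4.2}\le Z$. Since $\mathrm h(\delta)<0.3375$, Lemma 12 takes time
$$\tilde O\big(nm\,D^{-2.6/16}+m\sqrt{nm}\,D^{0.3375-0.5}\big)=\tilde O(nm\,D^{-0.1625})=\tilde O(nm\cdot n^{-0.076}).$$

The triples whose colors sum to zero can be tallied by FFT over $\mathbb Z_n\times\mathbb Z_q$ in $\tilde O(nq)$ time. By expanding the square, we can also compute, for each $w$, the sum of $x(e)^2$ over these triples. All false positives through $w$ have been listed exactly when the listed ones account for this sum.

Restrict $V_3$ to the vertices passing this test, tally by FFT, and subtract the listed false positives. Repeat with a new $q$ on the remaining vertices. After $O(\lg n)$ repetitions none remain.

(b) Use (a) to find the number $k_w$ of triples of $E$ through each $w\in V_3$. Group the vertices by the largest power of two $Q\le m/\max(k_w,n/G)$. Then $\sum_w m/Q=O(|E|+nm/G)$.

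If $Q<n^{0.012}$, inspect all triples through $w$, at cost $m\le(m/Q)n^{0.012}$. For each other group, choose labels so that every label sum is 1, and apply Lemma 12 with $\delta=\frac1{50}$. Repeat this $O(\lg n)$ times with fresh primes, and keep the triples with sum zero. Since $k_w\le m/Q\le\Delta/2$, all of $E$ is found.

Here $n^{0.01}\le D\le G^2$ and $\mathrm h(\delta)<0.1415$. The first term in Lemma 12 is thus $\tilde O(nm\cdot n^{-0.036})$, and the second is $\tilde O((m/Q)\,n^{0.0125})$ per vertex. ∎

### 5.3 Anchored Values via Frank–Tardos Rounding

We call a collection of reals *anchored* if each is given as an integer combination, with coefficients $n^{O(1)}$, of one common list of $\tilde O(G)$ reals, the *anchors*. Fischer, Polak, and Schmidt [12] introduced the idea of rounding only a short generating list, using the following theorem.

**Theorem 14** [14]. *Given reals $a_1,\dots,a_d$ and an integer $N$, one can compute integers $\bar a_1,\dots,\bar a_d$ of $O(d^3+d^2\lg N)$ bits such that $\sum c_ia_i$ and $\sum c_i\bar a_i$ have the same sign for every integer vector $c$ with $\|c\|_1<N$.*

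The algorithm needs only additions and comparisons of the reals; see [12]. It makes at most $d$ calls to lattice reduction on numbers of $O(d^2+d\lg N)$ bits. For $N=n^{O(1)}$, the classical bounds [21] give time $\tilde O(d^{13})$. This is $O(n)$ for $d=\tilde O(G)$.

**Lemma 15.** *Suppose that the values of an $m$-thin instance, together with a number $\lambda>0$, are anchored. Then we can*

*(a) solve the threshold problem in time $\tilde O(nm\cdot n^{-0.032})$;*

*(b) list the triples with $|x(e)|\le\lambda$ in time $\tilde O((K+nm/G)\,n^{0.0125})$, where $K$ is the number of triples with $|x(e)|\le2\lambda$.*

*Proof.* Apply Theorem 14 to the anchors, with $N$ a sufficiently large polynomial in $n$. This preserves all comparisons of triple sums with $0$, $\pm\lambda$, and $\pm2\lambda$. So we may assume that the anchors and values are integers of $\tilde O(G^3)$ bits. After scaling, $\lambda\ge3$. For $j\ge0$ define
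$$x^j(e)=\sum_{v\in e}\lfloor x_v/2^j\rfloor,\qquad\text{so that}\qquad x^j(e)\le x(e)/2^j<x^j(e)+3 .$$
Lemma 13 tallies or lists the triples with any prescribed value of $x^j(e)$.

(a) Let $N_j=\{e:|x^j(e)|\le3\}$. Since $x^j(e)-2x^{j+1}(e)\in\{0,1,2,3\}$, we have $N_j\subseteq N_{j+1}$. Once $j$ exceeds the bit length, $N_j$ contains every triple. A triple in $N_{j+1}\setminus N_j$ has the same sign as $x^j(e)$ and satisfies $2^j\le|x(e)|<12\cdot2^j$. Call level $j$ *active* if such a triple exists.

Only $\tilde O(G)$ levels are active; this is a form of Goemans's lemma [23]. Take $k$ active levels spaced at least five apart, and one such triple from each. Their sums more than double in absolute value at each step, so they have $2^k$ distinct subset sums. Each subset sum is an integer combination of the anchors with coefficients $n^{O(1)}$. Hence $2^k\le n^{\tilde O(G)}$, as claimed.

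We can compute $|N_j|$ with seven calls to Lemma 13(a). Binary search therefore finds all active levels with $\tilde O(G)$ calls. At an active level, split each side according to $\lfloor x_v/2^j\rfloor\bmod2$. This fixes $x^j(e)-2x^{j+1}(e)$, so $O(1)$ calls tally the negative triples in $N_{j+1}\setminus N_j$. Three more calls tally those in $N_0$. The total time is $\tilde O(G\cdot nm\cdot n^{-0.076})$.

(b) Choose $j$ with $\lambda/6<2^j\le\lambda/3$. List the triples with $-\lambda/2^j-3<x^j(e)\le\lambda/2^j$, using $O(1)$ calls to Lemma 13(b). They include all triples with $|x(e)|\le\lambda$, and all of them have $|x(e)|\le2\lambda$. ∎

### 5.4 Arbitrary Values via Spanning Trees

We may assume that every side is all of $\mathbb Z_n$, by adding vertices of weight zero. We may also assume that no triple has sum zero, by adding a symbolic positive infinitesimal to the values on $V_3$. This leaves the set of negative triples unchanged. It can be simulated because values are only combined linearly and compared.

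The next lemma assigns to each vertex a scale at which its value can be approximated by an anchored number. Generating numbers along paths in a sampled graph is an idea from [12]. We add edge lengths, so that one sample serves all scales, and analyze the sample in the manner of Karger, Klein, and Tarjan [20].

**Lemma 16.** *In $\tilde O(nG)$ time we can assign a number $\rho_v>0$ to every vertex so that the following hold.*

*(a) The expected number of triples with $|x(e)|<\max_{v\in e}\rho_v$ is $\tilde O(n^2/G)$.*

*(b) Given any $\tau>0$, we can find in $\tilde O(nG)$ time anchored numbers $\hat x_v$ with $|x_v-\hat x_v|\le\tau/100$, for all $v$ with $\rho_v\le\tau$. One of the anchors is $\theta=\tau/(200n)$.*

*Proof.* We define $\rho$ on $V_2\cup V_3$. A second run, with $V_1$ and $V_2$ exchanged, supplies $\rho$ on $V_1$.

View each triple $e=(u,v,w)$ as an edge $vw$ of length $|x(e)|$, *owned* by $u$. Each $u$ owns a perfect matching. Sample $\lceil\lg2n\rceil$ batches of $G$ independent uniform vertices of $V_1$, and add the vertices $0$ and $1$ to the sample. The edges owned by sampled vertices form a connected graph, since $n$ is prime. Its *$\tau$-components* are the components formed by its edges of length at most $\tau$. Let $\rho_v$ be the least $\tau$ for which the $\tau$-component of $v$ has at least $n/G$ vertices. Kruskal's algorithm computes these numbers.

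(a) Consider the following process, used only in the analysis. Break ties in length consistently. Start with all $n^2$ edges alive and with singleton clusters. In phase $j$, each cluster $C$ picks the shortest live edge leaving it whose owner is in batch $j$. It kills all shorter live edges leaving it, or all live edges leaving it if it has no pick. Then clusters are merged along the picks.

Order the owners by their shortest live edge leaving $C$, putting those with no such edge last. In expectation, at most $n/G$ owners precede the first member of the batch. Each owner has at most $|C|$ edges at $C$. So a phase kills at most $2n^2/G$ edges in expectation.

No pick is ever killed. An edge of batch $j$ is not killed in phase $j$, and afterwards a pick lies inside a cluster. The process is therefore a complete run of Borůvka's algorithm on the edges that survive to the end, and the picks form their minimum spanning forest. Consequently, the endpoints of every surviving edge $e$ lie in one $|x(e)|$-component.

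If a surviving edge also has $|x(e)|<\max(\rho_v,\rho_w)$, that component has fewer than $n/G$ vertices. The components containing $v$ are nested, so each $v$ has fewer than $n/G$ such partners $w$. Together with the killed edges, this gives $\tilde O(n^2/G)$ triples.

(b) At most $2G$ of the $\tau$-components have $n/G$ or more vertices. Choose a root and a spanning tree in each. The anchors are $\theta$, the values of the roots, and the values of the sampled vertices, from both runs.

Along a tree edge we have $x_v+x_w=-x_u+x(e)$, where $x_u$ is an anchor and $|x(e)|\le\tau$. Round $x(e)$ to a multiple of $\theta$ by binary search, and propagate values from the root. A path has fewer than $2n$ edges. So the error is at most $2n\theta=\tau/100$, and all coefficients are $O(n^2)$. ∎

**Theorem 17.** *The threshold problem can be solved in $\tilde O(n^{1.9685})$ time on a real RAM.*

*Proof.* Sort the $3n$ vertices by $\rho$. Build a balanced binary tree over this order, with leaves of size between $n^{0.968}$ and $3n^{0.968}$. Classify each triple by its last two vertices in the order. The triples whose last two vertices share a leaf can be enumerated directly in $O(n^{1.968})$ time.

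Assign every other triple to the node whose two children separate its last two vertices. Its last vertex is in the right child and its middle vertex is in the left child. Its first vertex is in the left child or precedes it. Thus the triples assigned to a node form nine instances, according to the side of the last vertex and which of the other two vertices lie in the left child. Each instance is $m$-thin, where $m$ is the smaller of $n$ and the size of the node. Over all instances, $\sum nm=\tilde O(n^2)$.

Consider one such instance. Rename its sides so that $V_3$ lies in the right child, and let $\tau$ be the largest $\rho$ in the left child. Then $\rho\le\tau$ on $V_1\cup V_2$, and $\rho\ge\tau$ on $V_3$.

*Anchoring the values.* On $V_1\cup V_2$, take the numbers $\hat x$ from Lemma 16(b). For each $w\in V_3$ that lies in a triple, find the number $\mu_w$ nearest to $-x_w$ among the sums $\hat x_u+\hat x_v$ over its triples. We do this by Lemma 9. The probes are direct comparisons, and the threshold problems are anchored, so Lemma 15(a) solves them.

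Let $\xi_w=x_w+\mu_w$. Clip $\xi_w$ to the interval $[-\tau,\tau]$ and round it to a multiple of $\theta$, obtaining $\hat\xi_w$. Set $\hat x_w=\hat\xi_w-\mu_w$. All values $\hat x$ are now anchored.

*Comparing signs.* Let $e=(u,v,w)$ be a triple and $\mu=\hat x_u+\hat x_v$. If $|\xi_w|\le\tau$, then
$$|x(e)-\hat x(e)|\le\tau/50+\theta<\tau/4.$$
Suppose instead that $\xi_w>\tau$; the case $\xi_w<-\tau$ is symmetric. By the choice of $\mu_w$, either $\mu\ge\mu_w$ or $\mu\le\mu_w-2\xi_w$. In the first case, $\hat x(e)\ge\tau$ and $x(e)\ge\xi_w-\tau/50>0$. In the second, $\hat x(e)<-\tau$ and $x(e)\le-\xi_w+\tau/50<0$. We conclude:

- If $|\hat x(e)|>\tau/4$, then $x(e)$ and $\hat x(e)$ have the same sign.
- If $|\hat x(e)|\le\tau/2$, then $|x(e)|<\tau\le\rho_w$.

*Tallying.* Tally the triples with $\hat x(e)<0$ by Lemma 15(a). List those with $|\hat x(e)|\le\tau/4$ by Lemma 15(b). Evaluate their true sums and correct the tally.

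Every triple belongs to at most one instance. By Lemma 16(a), the quantities $K$ in Lemma 15(b) therefore sum to $\tilde O(n^2/G)$ in expectation. The total time is
$$\tilde O\big(n^{1.968}+n^{2-0.032}+(n^2/G)\,n^{0.0125}\big)=\tilde O(n^{1.9685}).\qquad∎$$

Theorems 10 and 17 together give our result for the real RAM.

**Corollary 18.** *On a real RAM, $(\min,+)$ convolution, $(\mathrm{median},+)$ convolution, and $\ell_1$ and $\ell_\infty$ necklace alignment can be solved in $O(n^{1.969})$ expected time, with high probability.*

## 6 Conclusion

The linear decision tree complexity of $\ell_1$ necklace alignment, $(\mathrm{median},+)$ convolution, and sorting $X+Y$ is $\Theta(n\lg n)$. Two gaps remain for the other results.

For $(\min,+)$ convolution, Theorem 7 rules out an $\Omega(n\lg n)$ lower bound against randomized trees, but we know no lower bound above the trivial $\Omega(n)$. Do $O(n)$ expected queries suffice, as they do for the related set-maxima problem [16]? Can a deterministic tree achieve $o(n\lg n)$?

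For inputs that are $O(\lg n)$-bit integers, the proof of Lemma 15(a) has only $O(\lg n)$ levels, and our algorithms run in $\tilde O(n^{1.924})$ time. For real inputs we pay separately for each of $\tilde O(G)$ active levels, and we have not been able to remove this loss. Can these levels be processed together, so that real inputs cost no more than integers?

## References

[1] J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

[2] B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. *J. Comput. Syst. Sci.*, 2008.

[3] W. Bardales Roncalla, E. Laber, and F. Cicalese. Searching for a superlinear lower bounds for the maximum consecutive subsums problem and the (min,+)-convolution. arXiv:1509.05445, 2015.

[4] A. Björklund, T. Husfeldt, P. Kaski, and M. Koivisto. Trimmed Moebius inversion and graphs of bounded degree. *Theory Comput. Syst.*, 2010.

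[5] D. Bremner, T. M. Chan, E. D. Demaine, J. Erickson, F. Hurtado, J. Iacono, S. Langerman, M. Pătraşcu, and P. Taslakian. Necklaces, convolutions, and $X+Y$. arXiv:1212.4771, 2012.

[6] A. Carmel. 3SUM in $O(n^{1.921})$ time via selected-entries subset convolution. arXiv:2612.10907, 2026.

[7] T. M. Chan. More logarithmic-factor speedups for 3SUM, (median,+)-convolution, and some geometric 3SUM-hard problems. *ACM Trans. Algorithms* 16(1), 2019.

[8] T. M. Chan, R. Itakura, Z. Ma, and Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012, 2026.

[9] T. M. Chan, V. Vassilevska Williams, and Y. Xu. Hardness for triangle problems under even more believable hypotheses. STOC 2022.

[10] S. Chi, R. Duan, T. Xie, and T. Zhang. Faster min-plus product for monotone instances. STOC 2022.

[11] D. Dobkin and R. J. Lipton. A lower bound of $\frac12n^2$ on linear search programs for the knapsack problem. *J. Comput. Syst. Sci.*, 1978.

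[12] N. Fischer, A. Polak, and J. Schmidt. 3SUM is really hard: a real-to-integer reduction. arXiv:2610.10153, 2026.

[13] N. Fischer, A. Polak, and J. Schmidt. Real-to-integer reduction for all-pairs shortest paths. arXiv:2611.04847, 2026.

[14] A. Frank and É. Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. *Combinatorica*, 1987.

[15] M. L. Fredman. How good is the information theory bound in sorting? *Theoret. Comput. Sci.*, 1976.

[16] W. Goddard, C. Kenyon, V. King, and L. J. Schulman. Optimal randomized algorithms for local sorting and set-maxima. *SIAM J. Comput.*, 1993.

[17] M. Hopkins, D. M. Kane, S. Lovett, and G. Mahajan. Point location and active learning: learning partitions almost optimally. FOCS 2020.

[18] D. M. Kane, S. Lovett, and S. Moran. Generalized comparison trees for point-location problems. arXiv:1804.08237, 2018.

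[19] D. M. Kane, S. Lovett, and S. Moran. Near-optimal linear decision trees for $k$-SUM and related problems. *J. ACM*, 2019. arXiv:1705.01720.

[20] D. R. Karger, P. N. Klein, and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM*, 1995.

[21] A. K. Lenstra, H. W. Lenstra, and L. Lovász. Factoring polynomials with rational coefficients. *Math. Ann.*, 1982.

[22] N. Littlestone and M. Warmuth. Relating data compression and learnability. Manuscript, 1986.

[23] T. Radzik. Fractional combinatorial optimization. In *Handbook of Combinatorial Optimization*, 1998.

[24] G. Toussaint. The geometry of musical rhythm. JCDCG 2004.

[25] R. R. Williams. Faster all-pairs shortest paths via circuit complexity. *SIAM J. Comput.*, 2018.
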